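\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{subLemma}[subsubsection]{Lemma}
\newtheorem{subTheorem}[subsubsection]{Theorem}
\makeatletter
\let\c@equation=\c@subsubsection
\makeatother
\renewcommand{\theequation}{\thesubsubsection}

\newcommand{\ol}{\overline}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\calO}{\mathcal O}
\newcommand{\calE}{\mathcal E}
\newcommand{\calM}{\mathcal M}
\newcommand{\rmH}{\mathrm H}
\newcommand{\bH}{\mathbf H}
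\newcommand{\NS}{\mathrm{NS}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\hat h}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title{Integral points in depth three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the theorems of Siegel and Faltings, a curve with non-abelian
fundamental group has finitely many integral points. Non-abelian
Chabauty looks for the reason in the unipotent completion of that
group. In higher dimension, being non-abelian is not enough: the torus
torsors over abelian varieties that underlie geometric quadratic
Chabauty have fundamental groups of Heisenberg type, and dense sets of
integral points.

We prove that these torsors account for all exceptions. If the
integral points of a smooth quasi-projective variety over a number
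field are Zariski dense, then its unipotent fundamental group is that
of such a torsor. So one torsion-free nilpotent quotient of class
three forces the integral points into a proper closed subset. Nothing
is assumed about the dimension, the field, Mordell--Weil ranks or
Galois cohomology.

We deduce a sharp inequality between the first two Betti numbers of a
variety with dense integral points, which for curves is the theorem of
Siegel and Faltings. We also deduce that the solvable linear quotients
of its fundamental group are virtually nilpotent of class at most two.

\noindent Keywords: integral points, unipotent fundamental group,
non-abelian Chabauty, Lang--Vojta conjecture.\\
\noindent 2020 Mathematics Subject Classification: 14G05, 11G35, 14F35, 11J97.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth curve over a number field has finitely many integral points
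as soon as its fundamental group is not abelian. This is what the
theorems of Siegel and Faltings say together. Kim's programme
(\cite{Kim1}, \cite{Kim2}) looks for the cause in the unipotent
fundamental group, one step of the lower central series at a
time. Depth one is Chabauty's method, and takes place in the
jacobian. Depth two is quadratic Chabauty~\cite{BD}. Edixhoven and
Lido~\cite{EL} showed that it takes place in a torsor $T$ under a
torus over the jacobian, with fundamental group of Heisenberg
type. Both methods need a bound on the Mordell--Weil rank. For recent
progress on curves in large depth, see~\cite{Zeh}.

What does the unipotent fundamental group say about integral points on
a variety of \emph{any} dimension? Hadian~\cite{Had} treats certain
varieties of mixed Tate type, Hast~\cite{Has} proves degeneracy of
integral points under hypotheses on dimensions of Selmer varieties,
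and Dogra~\cite{Dog} asks about more general varieties with
non-abelian unipotent fundamental group. The criterion cannot be that
the group is non-abelian, because $T$ itself has a dense set of
integral points over a suitable number field.

This article answers the question as far as Zariski density is
concerned. Its main result, Theorem~\ref{thm:main}, says that the
unipotent fundamental groups of smooth varieties with a dense set of
integral points are \emph{exactly} those of the torus torsors over
abelian varieties. In particular, if the third graded piece of the
lower central series has positive rank, then the integral points are
not dense, over any ring of $S$-integers. One consequence,
Corollary~\ref{cor:betti}, is that density implies
\[
b_2\;\geq\;\binom{b_1}{2}-\binom{q}{2},
\]
where the $b_i$ are the Betti numbers and $q\leq b_1/2$ is the
irregularity of a smooth compactification. Equality occurs for all
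values of $b_1$ and~$q$. Another consequence,
Corollary~\ref{cor:solv}, treats all solvable linear quotients of the
fundamental group.

For projective varieties the theorem is an easy consequence of
Faltings's theorem on subvarieties of abelian varieties~\cite{Fa2}. The
group is then abelian, in line with Campana's abelianity
conjecture~\cite{Cam}. Our subject is the open case. Its counterpart
in complex geometry, with special varieties in the place of varieties
with dense integral points, is studied by Cadorel, Deng and
Yamanoi~\cite{CDY}. They prove virtual nilpotency of linear quotients,
and point out the Heisenberg examples. See \cite{AC}, \cite{Rog}
and~\cite{CDHP} for results on the nilpotency class. A basic fact on
that side is that the Albanese map of a special variety has connected
general fibres. The arithmetic analogue of this fact contains the
Bombieri--Lang conjecture for ramified covers of abelian varieties,
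and we have to manage without it. The substitute is a height
inequality on such covers, Theorem~\ref{thm:height}, which we prove by
the method of Vojta and Faltings. For blow-ups of abelian surfaces it
is the bound on greatest common divisors conjectured
in~\cite{Sil}. That case was recently proved in~\cite{Blow}, also by
that method. The same preprint mentions announced proofs of Vojta's
conjecture in general. We use neither.

Section~\ref{sec:torsors} contains the statements and the
strategy. Section~\ref{sec:topology} computes the third graded piece in
terms of boundary divisors. Section~\ref{sec:points} derives the main
theorem and its corollaries from the height inequality, which is
proved in Section~\ref{sec:heights}. Section~\ref{sec:examples} gives
two examples. Section~\ref{sec:remarks} discusses what remains. In
particular, the proof is not effective, so the problem of determining
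the points is left open.

\section{Torsors and fundamental groups}\label{sec:torsors}

Varieties are quasi-projective and geometrically integral, over a
number field $K\subset\C$. We enlarge $K$ whenever that is
convenient. Cohomology and fundamental groups are those of the complex
points. We say that $X$ has \emph{potentially dense integral points}
if, after enlarging~$K$, there are a finite set $S$ of places,
containing the infinite ones, and a separated model of $X$ of finite
type over $\calO_{K,S}$ whose $\calO_{K,S}$-points are Zariski dense
in~$X$. This property passes
\begin{itemize}
\item from the source of a dominant morphism to its target, by
  spreading out;
\item from the target of a proper birational morphism to its source,
  by the valuative criterion;
\item from a variety to its connected finite \'etale covers, by the
  theorems of Chevalley--Weil and Hermite.
\end{itemize}

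Let $\Gamma_1=\pi_1(X)$ and $\Gamma_{k+1}=[\Gamma_1,\Gamma_k]$, and put
$\gr_k(X)=(\Gamma_k/\Gamma_{k+1})\otimes\Q$. These are the graded
pieces of the unipotent (Malcev) completion $\pi_1^{\mathrm{un}}(X)$
over~$\Q$. If $\gr_3(X)=0$, then $\gr_k(X)=0$ for all $k\geq3$. The
space $\gr_3(X)$ is non-zero if and only if $\pi_1(X)$ has a
torsion-free nilpotent quotient of class three.

Let $A$ be an abelian variety, possibly zero, and let $L_1,\dots,L_n$
be line bundles on it. Let $L_i^\times$ be the complement of the zero
section in~$L_i$. We call
\[
T=L_1^\times\times_A\dots\times_AL_n^\times
\]
a \emph{torus torsor} over~$A$. Its fundamental group is a central
extension of $\rmH_1(A,\Z)$ by~$\Z^n$. Up to sign, the commutator
pairing is given by the classes $c_1(L_i)$ in $\ext^2\rmH^1(A,\Z)$;
compare \cite[\S9.1]{EL}.

\begin{Lemma}\label{lem:dense}
Every torus torsor has potentially dense integral points.
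\end{Lemma}
\begin{proof}
Enlarge $K$ so that $A(K)$ is dense (see for
example~\cite[\S3]{HT}). Choose $S$ such that $A$ and the $L_i$ extend
to an abelian scheme with line bundles over $\calO_{K,S}$, and such
that this ring is principal with infinite unit group. Then every point
of $A(K)$ lifts to an integral point of~$T$. The lifts form an orbit
of $(\calO_{K,S}^\times)^n$, which is dense in the fibre.
\end{proof}

\begin{Theorem}\label{thm:main}
Let $X$ be a smooth variety with potentially dense integral
points. Then $\gr_3(X)=0$, and $\pi_1^{\mathrm{un}}(X)$ is isomorphic to
$\pi_1^{\mathrm{un}}(T)$ for a torus torsor $T$ over the Albanese
variety of a smooth compactification of~$X$.
\end{Theorem}

\begin{Corollary}\label{cor:betti}
Let $X$ be a smooth variety with potentially dense integral points,
and let $q$ be the irregularity of a smooth compactification. Then
\[
b_2(X)\geq\binom{b_1(X)}{2}-\binom q2 .
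\]
For all integers $b_1\geq 2q\geq0$ there is such an $X$ for which
equality holds.
\end{Corollary}

The curves that violate this inequality are exactly the hyperbolic
ones.

\begin{Corollary}\label{cor:solv}
Let $X$ be a smooth variety with potentially dense integral points. If
the image of a representation $\pi_1(X)\to\mathrm{GL}_n(\C)$ is
virtually solvable, then it is virtually nilpotent of class at most
two.
\end{Corollary}

The strategy is as follows. By the theorems of Faltings and Vojta, the
map from $X$ to its semi-abelian Albanese variety is dominant. Hodge
theory then leaves little room in depth three. A non-zero element of
the dual of $\gr_3(X)$ gives a divisor, supported on the boundary
of~$X$, whose class comes from the abelian part~$A$, and none of whose
components dominates~$A$. This divisor descends to a variety $Y$ that
is generically finite over a quotient of~$A$. Integral points do not
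meet it outside~$S$, so their height with respect to its support is
small. The height inequality says that this height is large.

\section{From topology to divisors}\label{sec:topology}

Let $X$ be smooth. Choose a smooth projective compactification $\ol X$
whose boundary is a divisor with simple normal crossings, with
components~$D_i$. Let $a\colon\ol X\to A$ be the Albanese map. Let
$\alpha\colon X\to G$ be the map to the semi-abelian Albanese variety,
which is an extension of $A$ by a torus. The map $\alpha^*$ is an
isomorphism on~$\rmH^1$, and it identifies the invariant $1$-forms on
$G$ with
\[
F^1\rmH^1(X,\C)=\rmH^0\bigl(\ol X,\Omega^1(\log{\textstyle\sum} D_i)\bigr).
\]
\emph{In this section we assume that $\alpha$ is dominant.} Then $a$ is
surjective, and so $a^*$ is injective on rational cohomology in every
degree. We identify $\rmH^j(A)$ with $\ext^j\rmH^1(\ol X)$.

\begin{Lemma}\label{lem:cup}
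The kernel of the cup product $\ext^2\rmH^1(X,\Q)\to\rmH^2(X,\Q)$ is
contained in the subspace $\NS(A_\C)_\Q$ of $\ext^2\rmH^1(\ol X,\Q)$.
\end{Lemma}
\begin{proof}
The kernel is a mixed Hodge substructure. The Hodge types that can
occur in $\ext^2\rmH^1(X)$ are $(2,0)$, $(1,1)$, $(0,2)$, $(2,1)$,
$(1,2)$ and $(2,2)$, and its $F^2$ is the space of invariant $2$-forms
on~$G$. As $\alpha$ is dominant, a non-zero invariant $2$-form pulls
back to a non-zero logarithmic form. Such a form has a non-zero class
in $\rmH^2(X,\C)$, by \cite[3.2.13--14]{Del}. So the kernel has
$F^2=0$. By Hodge symmetry it is pure of type $(1,1)$. It therefore
lies in $W_2=\ext^2\rmH^1(\ol X)$, and the Lefschetz theorem on
$(1,1)$-classes applies.
\end{proof}

For the rest of this section we use complex coefficients. Put
$V=\rmH^1(\ol X)$, and let $V_2\subset\ext^2V$ be the kernel of
Lemma~\ref{lem:cup}. Let $P=\bigoplus_i\C D_i$ be the space of boundary
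divisors, and $\cl\colon P\to\rmH^2(\ol X)$ the class map. We define
\[
P_0=\ker(\cl),\qquad P_A=\cl^{-1}\bigl(a^*\rmH^2(A)\bigr).
\]
All these spaces are defined over~$\Q$.

\begin{Proposition}\label{prop:gr3}
The space $\mathrm{Hom}(\gr_3(X),\C)$ is isomorphic to
\[
\Xi=\Bigl\{\,\sum_i r_i\otimes D_i\in V\otimes P_A\;:\;
r_i|_{D_i}=0\text{ in }\rmH^1(D_i)\text{ for all }i\,\Bigr\}.
\]
If it is zero, then
\[
b_2(X)\geq\binom{b_1(X)}2-\dim V_2+\dim\ker\bigl(V\otimes V_2\to\ext^3V\bigr).
\]
\end{Proposition}
\begin{proof}
By Morgan's theorem \cite[Theorem~9.6]{Mor}, the complex minimal model
of $X$ is that of the differential graded algebra $\calE$ formed by the
first term of the weight spectral sequence. This algebra has a second
grading, by weight, which is preserved by the differential. Its
cohomology algebra is $\mathrm{Gr}^W\rmH^*(X)$. In low degrees,
\[
\calE^1=V\oplus P,\qquad
\calE^2=\rmH^2(\ol X)\oplus\bigoplus_i\rmH^1(D_i)\oplus
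\bigoplus_{i<j}\rmH^0(D_i\cap D_j),
\]
with weights $1,2$ and $2,3,4$ respectively. The subalgebra
$\rmH^*(\ol X)$ has zero differential, the differential on $P$
is~$\cl$, and the product of $r\in V$ and $D_i\in P$ is~$r|_{D_i}$.

We follow Sullivan's construction of the $1$-minimal
model~\cite{Sul}. Its generators at the $k$th stage form the dual of
$\gr_k(X)\otimes\C$. Those of the first stage are
$V_1=\rmH^1(\calE)=V\oplus P_0$. Those of the second stage are the
kernel of $\ext^2V_1\to\rmH^2(\calE)$. By Lemma~\ref{lem:cup} and
strictness for the weight filtration, this kernel is~$V_2$. It consists
of the elements of $\ext^2V=\rmH^2(A)$ whose pullback lies
in~$\cl(P)$. Choose a linear map $\delta\colon V_2\to P$ with
$\cl\circ\delta=a^*$. As $a^*$ is injective, $\delta$ identifies
$P_0\oplus V_2$ with~$P_A$.

The second stage is then the exterior algebra
$\calM=\ext(V\oplus P_0\oplus V_2)$. Its differential is zero on~$V_1$,
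and on $V_2$ it is the inclusion in~$\ext^2V$. Give $V_2$ weight~$2$.
The morphism $\calM\to\calE$ defined by $\delta$ preserves weights. The
generators of the third stage are the kernel of
$\rmH^2(\calM)\to\rmH^2(\calE)$, and we compute it weight by weight.

In weight $2$ the source is $\ext^2V/V_2$, which injects.

In weight $4$ the cochains are
$\ext^2P_0\oplus(P_0\otimes V_2)\oplus\ext^2V_2$. The differential embeds
the second summand in $\ext^2V\otimes P_0$ and the third in
$\ext^2V\otimes V_2$. So the cocycles are $\ext^2P_0$, which injects by
Lemma~\ref{lem:cup}.

In weight $3$ neither algebra has coboundaries in degree~$2$. The
cochains of $\calM$ are $V\otimes P_A$, and $\xi=\sum r_i\otimes D_i$ is
sent to $(r_i|_{D_i})_i$. If this image is zero, then $\de\xi\in\ext^3V$
has image zero in $\rmH^3(\ol X)$, and so $\de\xi=0$ because $a^*$ is
injective. Hence the kernel in weight $3$ is~$\Xi$.

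This proves the first claim. If $\Xi=0$, then $\rmH^2(\calM)$ injects
into $\rmH^2(\calE)$. The computation above shows that the dimension of
$\rmH^2(\calM)$ is the right hand side of the inequality.
\end{proof}

We call a divisor \emph{vertical} for a surjective morphism if none of
its components dominates the target.

\begin{Corollary}\label{cor:vertical}
If $\gr_3(X)\neq0$, then there is a non-zero divisor $Z$ on~$\ol X$,
supported on the boundary and vertical for~$a$, whose numerical class
lies in $a^*\NS(A_\C)_\Q$.
\end{Corollary}
\begin{proof}
The space $\Xi$ is defined over~$\Q$. Let $\sum r_i\otimes D_i$ be a
non-zero rational element of it. Choose a linear form $\phi$ on
$\rmH^1(\ol X,\Q)$ such that $Z=\sum\phi(r_i)D_i$ is non-zero and has
integer coefficients. Then $Z$ lies in~$P_A$, so its class is the
pullback of a rational element of~$V_2$, and Lemma~\ref{lem:cup}
applies. If $D_i$ dominates~$A$, then $\rmH^1(A)\to\rmH^1(D_i)$ is
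injective, and so $r_i=0$. Hence $Z$ is vertical.
\end{proof}

\section{Integral points, boundary divisors and degeneracy}\label{sec:points}

A sequence of points of a variety is \emph{generic} if every proper
closed subset contains only finitely many of its terms. A dense set of
$K$-points contains a generic sequence, because there are only
countably many closed subsets over~$K$. We use two known theorems.
\begin{itemize}
\item[(F)] (Faltings \cite[Theorem~2]{Fa1}.) Let $A$ be an abelian
  variety over~$K$, let $E\subsetneq A$ be a closed subvariety, $v$ a
  place and $\eps>0$, and let $h$ be an ample height. Then
  $-\log\mathrm{dist}_v(x,E)\leq\eps h(x)$ for all but finitely many
  $x$ in $(A\setminus E)(K)$.
\item[(V)] (Faltings \cite{Fa2}, Vojta \cite{Voj}.) A closed
  subvariety of a semi-abelian variety that has potentially dense
  integral points is a translate of an algebraic subgroup.
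\end{itemize}
Our third tool is the next theorem. Its proof takes up
Section~\ref{sec:heights}.

\begin{Theorem}\label{thm:height}
Let $Y$ be a smooth projective variety over~$K$, and $a\colon Y\to A$ a
surjective and generically finite morphism to a non-zero abelian
variety. Let $\theta$ be a symmetric very ample line bundle on~$A$,
with N\'eron--Tate height~$\hh$. Let $N$ be a globally generated line
bundle on~$Y$, and $t$ a positive rational number such that the class
$a_*N-t\deg(a)\,\theta$ is ample. Then every generic sequence $(y_k)$
in $Y(K)$ satisfies
\[
\liminf_{k\to\infty}\frac{h_N(y_k)}{\hh(a(y_k))}\geq t .
\]
\end{Theorem}

\begin{Proposition}\label{prop:ample}
Let $a\colon Y\to A$ be as in Theorem~\ref{thm:height}, and let $B$ be
an effective divisor on $Y$ such that $a_*B$ is ample. Then
$Y\setminus B$ does not have potentially dense integral points.
\end{Proposition}
\begin{proof}
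Suppose that $(y_k)$ is a generic sequence of $S$-integral points of
$Y\setminus B$, and put $h_k=\hh(a(y_k))$. By Northcott's theorem,
$h_k\to\infty$. Up to a bounded error, $h_B(y_k)$ is the sum of the
local heights at the places of~$S$. Each of these is at most a constant
times $-\log\mathrm{dist}_v(a(y_k),a(B))$, plus~$O(1)$. So (F) gives
$h_B(y_k)\leq o(h_k)$.

Choose $n\geq1$ such that $a_*\calO_Y(B)\otimes\theta^{\otimes n}$ is
globally generated. Over the open subset of $A$ where $a$ is finite,
the system $|B+na^*\theta|$ then has no base points. The complement of
that subset has codimension at least two. Resolve the base ideal, and
keep the names $Y$, $a$, $B$ and $y_k$ on the resolution. We get
\[
B+na^*\theta\sim N+F,
\]
with $N$ globally generated, $F$ effective and $a_*F=0$. Now
$a_*N\equiv a_*B+n\deg(a)\theta$, so Theorem~\ref{thm:height} applies
with some $t>n$. As $h_F(y_k)$ is bounded below, we find
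$h_B(y_k)\geq(t-n-o(1))h_k$. This is a contradiction.
\end{proof}

To pass from $\ol X$ to a generically finite cover we need a standard
lemma.

\begin{Lemma}\label{lem:neg}
Let $f\colon X'\to Y$ be a surjective morphism of smooth projective
complex varieties. Let $Z$ be a vertical $\Q$-divisor on $X'$ that has
degree zero on every curve contracted by~$f$.
\begin{enumerate}
\item If the image of the support of $Z$ has codimension at least two,
  then $Z=0$.
\item If $f$ has connected fibres, then $Z$ is the pullback of a
  $\Q$-divisor on~$Y$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For~1, suppose that $Z\neq0$. Cut $Y$ by general hyperplanes until the
image of the support of $Z$ is finite and non-empty. Then cut the
inverse image in $X'$ by general hyperplanes until it is a surface.
This surface has two-dimensional image, and $Z$ restricts to a
non-zero combination of contracted curves on it. By the Hodge index
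theorem its square is negative, which contradicts the hypothesis.

For~2, apply Zariski's lemma over the generic point of each prime
divisor $B$ of~$Y$. It shows that, over that point, $Z$ is a rational
multiple of~$f^*B$. Subtract these multiples and apply~1.
\end{proof}

\begin{Proposition}\label{prop:vertical}
Let $X$ be open in a smooth projective variety~$\ol X$, and let
$a\colon\ol X\to A$ be a surjective morphism to an abelian variety.
Suppose that there is a non-zero divisor~$Z$, supported on
$\ol X\setminus X$ and vertical for~$a$, whose numerical class lies in
$a^*\NS(A_\C)_\Q$. Then $X$ does not have potentially dense integral
points.
\end{Proposition}
\begin{proof}
Take a counterexample with $\dim A$ minimal. As $Z$ is non-zero and
vertical, $A\neq0$. We may replace $\ol X$ by a smooth projective
birational model above it, $X$ by its inverse image, and $Z$ by a
multiple of its pullback.

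Let $Y$ be a resolution of the Stein factor of~$a$. After such a
replacement, $a$ factors as
\[
\ol X\xrightarrow{\;f\;}Y\xrightarrow{\;b\;}A,
\]
where $f$ has connected fibres and $b$ is generically finite. By
Lemma~\ref{lem:neg} we may assume that $Z=f^*Z_Y$ for a divisor
$Z_Y=Z^+-Z^-$ on~$Y$, with $Z^\pm$ effective. Blow up the ideal
$\calO(-Z^+)+\calO(-Z^-)$, resolve, and modify $\ol X$ once more. Then
the positive and negative parts of the pullback of $Z_Y$ are disjoint,
and we call them $Z^\pm$ again. Put $B=Z^++Z^-$. No cancellation can now
occur in~$f^*Z_Y$, so $f$ maps $X$ dominantly to $Y\setminus B$. By
Proposition~\ref{prop:ample}, the effective divisor $b_*B$ is not
ample.

Hence there is a non-zero abelian subvariety $A'$ of $A$ that
stabilises every component of~$b_*B$. (If $b_*B=0$, take $A'=A$.) The
class of $Z_Y$ is a pullback from~$A$, because $f^*$ is injective on
numerical classes. By the projection formula it is the pullback of
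$b_*Z_Y/\deg(b)$, and therefore it comes from~$A/A'$.

A general coset of $A'$ is disjoint from~$b_*B$. So it meets $b(B)$ in
codimension at least two. By part~1 of Lemma~\ref{lem:neg}, applied to
each connected component of the inverse image of the coset, $Z_Y$ is
zero on that inverse image. Thus $Z$ is vertical for $\ol X\to A/A'$.
This contradicts the minimality of~$\dim A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (V), the closure of $\alpha(X)$ is a translate of a subgroup of~$G$.
As $\alpha^*$ is injective on~$\rmH^1$, it is all of~$G$. So
Section~\ref{sec:topology} applies. Corollary~\ref{cor:vertical} and
Proposition~\ref{prop:vertical} give $\gr_3(X)=0$.

The Lie algebra of $\pi_1^{\mathrm{un}}(X)$ is therefore nilpotent of
class at most two. Such an algebra is determined by its bracket
$\ext^2\gr_1\to\gr_2$. This bracket is dual to the inclusion of the
kernel of the cup product in $\ext^2\rmH^1(X,\Q)$. By
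Lemma~\ref{lem:cup}, that kernel has a basis $c_1(L_1),\dots,c_1(L_k)$
with $L_i$ line bundles on~$A$. The torus torsor given by the $L_i$ and
by $b_1(X)-2\dim A$ trivial line bundles has the same bracket.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
Put $k=\dim V_2$ and $\kappa=\dim\ker(V\otimes V_2\to\ext^3V)$. By
Theorem~\ref{thm:main} and Proposition~\ref{prop:gr3}, it suffices to
show that $k-\kappa\leq\binom q2$. This is clear if $k\leq\binom q2$,
so assume that $k>\binom q2$; in particular $q\geq1$. As $V_2$ has type
$(1,1)$, the image of $V\otimes V_2$ lies in the parts of type $(2,1)$
and $(1,2)$. Together these have dimension $2q\binom q2$. Hence
\[
\kappa\geq2q\Bigl(k-\binom q2\Bigr)\geq k-\binom q2 .
\]
The cases of equality are constructed in Section~\ref{sec:sharp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:solv}]
After passing to a finite \'etale cover, the Zariski closure $\mathbf G$
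of the image is connected and solvable. If $\mathbf G$ is nilpotent,
it is the product of a torus and a unipotent group. The latter is a
quotient of $\pi_1^{\mathrm{un}}(X)_\C$, so it has class at most two.

Suppose that $\mathbf G$ is not nilpotent. Then a maximal torus acts
non-trivially on the abelianisation of the unipotent radical, and so
$\mathbf G$ surjects onto the affine group of the line. This gives a
character $\chi$ of infinite order with $\rmH^1(X,\C_\chi)\neq0$. The
characters with non-zero $\rmH^1$ form a finite union of torsion
translates of subtori (\cite{Ara}, \cite[Theorem~1.1]{BW}). The one that
contains $\chi$ has positive dimension. On a suitable finite cyclic
cover $X'$ of~$X$, it gives a subtorus of positive dimension whose
characters all have non-zero~$\rmH^1$. By
\cite[Proposition~V.1.7]{Ara}, $X'$ maps onto a hyperbolic curve with
connected general fibre. So $\pi_1(X')$ surjects onto a free group of
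rank two, and $\gr_3(X')\neq0$. This contradicts
Theorem~\ref{thm:main}.
\end{proof}

\section{Heights on covers of abelian varieties}\label{sec:heights}

Here we prove Theorem~\ref{thm:height}. The plan is that of
Faltings~\cite{Fa1}. We find a line bundle on a power of $Y$ for which
a suitable point has negative height, we construct a small section of
it, and we use the product theorem to show that this section does not
vanish too much at the point. Two steps differ from~\cite{Fa1}. Our
line bundle need not be nef, and we get its sections from Morse
inequalities and the law of large numbers, a combination that
Demailly~\cite{Dem2} uses for jet differentials. And we do not run an
induction over product subvarieties. We choose a minimal family of
subvarieties of small height once, and take a leading coefficient
along its fibres.

Put $g=\dim A$. Replacing $N$ by a multiple, we assume that $t$ is an
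integer. We write line bundles additively, and we write $\theta$ also
for~$a^*\theta$. Sums over the places $v$ of $K$ carry the weights
$[K_v:\Q_v]/[K:\Q]$, and $\C_v$ is the completed algebraic closure
of~$K_v$. The letter $C$ denotes constants, and $c_v$ denotes families
of constants $\geq1$ that are equal to $1$ for almost all~$v$. They may
change from line to line. They never depend on the points $y_k$, nor on
the parameters $s$, $\ell$ and $\eps$ that appear below.

\subsection{A line bundle with many sections}

Let $m\geq2$ and $\Lambda\geq1$ be integers. Let $s=(s_1,\dots,s_m)$ be
a decreasing sequence of positive integers, and put $d_i=s_i^2$. An
index $i$ on a line bundle means pullback from the $i$th factor
of~$Y^m$. For $i\geq2$ we define
\[
b_i^\pm\colon Y^m\to A,\qquad (y_1,\dots,y_m)\mapsto s_1a(y_1)\pm s_ia(y_i),
\]
and we put
\begin{equation}\label{eq:M}
M_s=\sum_{i=1}^md_i(N-t\theta)_i+\Lambda\sum_{i=2}^m(b_i^-)^*\theta .
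\end{equation}

\begin{subLemma}\label{lem:volume}
There are $m$, $\Lambda$ and $c>0$ such that, for every $s$ and all
$\ell$ that are large enough in terms of~$s$,
\[
h^0(Y^m,\ell M_s)\geq c\prod_i(\ell d_i)^g .
\]
\end{subLemma}
\begin{proof}
Let $\omega$ be the invariant K\"ahler form on $A(\C)$ that represents
$c_1(\theta)$, and let $\nu\geq0$ be a smooth form that represents
$c_1(N)$. Let $\mu$ be the probability measure on $Y(\C)$ proportional
to~$a^*\omega^g$. At a point $y$ where $a$ is \'etale, $\nu$ gives a
semipositive hermitian form on the Lie algebra of~$A$. We write it as a
matrix $\nu(y)$ in a basis that is orthonormal for~$\omega$. Every minor
of $\nu(y)$ is $\mu$-integrable, because it is the density of a smooth
form $\nu^j\wedge a^*\eta$ with $\eta$ invariant. The mean $\ol\nu$ of
$\nu(y)$ is the invariant form that represents $a_*c_1(N)/\deg(a)$. So
our hypothesis says that $\ol\nu-t$ is positive definite.

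For a hermitian matrix~$Q$, let $\det_1Q$ be $\det Q$ if $Q$ has at most
one negative eigenvalue, and $0$ otherwise. On the $i$th factor we use
$s_i\,\de a$ to identify tangent vectors with elements $v_i$ of the Lie
algebra. The curvature form of $M_s$ then becomes
\[
Q_\Lambda=\sum_{i=1}^m(\nu(y_i)-t)(v_i)+\Lambda\sum_{i=2}^m|v_1-v_i|^2,
\]
which does not depend on~$s$. Demailly's Morse inequality~\cite{Dem1}
says that, for a hermitian line bundle $L$ on a compact complex
$n$-fold, $h^0(\ell L)\geq(\ell^n/n!)\int c_1(L)^n-o(\ell^n)$, where the
integral is over the set on which the curvature has at most one
negative eigenvalue. In our situation this reads
\[
h^0(\ell M_s)\geq c_m\,I(m,\Lambda)\prod_i(\ell d_i)^g-o(\ell^{gm}),\qquad
I(m,\Lambda)=\int{\det}_1Q_\Lambda\;\de\mu^m ,
\]
with $c_m>0$ independent of~$s$. It remains to make $I(m,\Lambda)$
positive.

First fix $m$ and let $\Lambda\to\infty$. Put
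$\nu_m=\frac1m\sum_i\nu(y_i)$. Taking the Schur complement in the
variables $v_1$ and $v_i-v_1$, we see that
$\Lambda^{-g(m-1)}\det_1Q_\Lambda$ tends to $m^g\det_1(\nu_m-t)$. Let
$Q_\Lambda^+$ be $Q_\Lambda$ with $-t$ replaced by~$+t$. Then
$\pm Q_\Lambda\leq Q_\Lambda^+$. Also, $\det Q_\Lambda^+$ is a polynomial
in $\Lambda$ of degree $g(m-1)$ with non-negative coefficients. Hence
\[
\Lambda^{-g(m-1)}|{\det}_1Q_\Lambda|\leq\det Q_1^+ .
\]
The right hand side is the density of a smooth form, so it is
integrable. By dominated convergence, it suffices to find $m$ such that
the expectation $\mathbb E\det_1(\nu_m-t)$ is positive.

Now let $m\to\infty$, with the $y_i$ independent of law~$\mu$. By the law
of large numbers, $\nu_m\to\ol\nu$ almost surely. By multilinearity,
$\det(\nu_m+t)$ is the average of $m^g$ mixed discriminants of the
matrices $\nu(y_i)+t$. Those with distinct indices have expectation
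$\det(\ol\nu+t)$. The others form a proportion $O(1/m)$, and their
expectations are bounded, by independence and the integrability of
minors. So $\det(\nu_m+t)$ tends to $\det(\ol\nu+t)$ almost surely, and
its expectation does too. As
$|\det_1(\nu_m-t)|\leq\det(\nu_m+t)$, the generalised dominated
convergence theorem gives
$\mathbb E\det_1(\nu_m-t)\to\det(\ol\nu-t)>0$.
\end{proof}

From now on, $m$ and $\Lambda$ are fixed as in this lemma.

\subsection{A small section}

Put $e_1=2(m-1)$ and $e_i=2$ for $i\geq2$. Choose a very ample $H$ on $Y$
such that $H+N-t\theta$ and all the $H-N+(t-\Lambda e_i)\theta$ are
globally generated. Put $\bH=\sum_id_iH_i$. The theorem of the cube
gives $(b_i^-)^*\theta+(b_i^+)^*\theta=2d_1\theta_1+2d_i\theta_i$, and so
\begin{equation}\label{eq:pm}
\begin{aligned}
\bH+M_s&=\sum_id_i(H+N-t\theta)_i+\Lambda\sum_{i\geq2}(b_i^-)^*\theta,\\
\bH-M_s&=\sum_id_i\bigl(H-N+(t-\Lambda e_i)\theta\bigr)_i
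  +\Lambda\sum_{i\geq2}(b_i^+)^*\theta .
\end{aligned}
\end{equation}
We give $N$ and $H$ the adelic metrics defined by bases of their global
sections. We rigidify $\theta$ and give it its canonical metric
\cite[\S9.5]{BG}, for which the cube isomorphisms are isometries. All
other bundles get the induced metrics.

Fix generating sections of $\theta$ and of the bundles on $Y$ that occur
in~\eqref{eq:pm}. Raise their pullbacks to the powers $d_i$
and~$\Lambda$, and multiply them, taking one from each summand. This
gives generating sections $u_1,\dots,u_R$ of $\bH-M_s$, with $R$
independent of~$s$, and a non-zero section $u$ of $\bH+M_s$. At every
point of $Y^m(\C_v)$ they satisfy
\begin{equation}\label{eq:u}
c_v^{-d_1}\leq\max_j\|u_j\|_v\leq c_v^{d_1},\qquad\|u\|_v\leq c_v^{d_1}.
\end{equation}

\begin{subLemma}\label{lem:siegel}
For every $s$ and all large $\ell$ there is a non-zero section $F$ of
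$\ell M_s$ over $K$ such that the sections $F_j=Fu_j^\ell$ of $\ell\bH$
satisfy
\[
\sum_v\log\max_j\sup_{Y^m(\C_v)}\|F_j\|_v\leq C\ell d_1 .
\]
\end{subLemma}
\begin{proof}
The sections of $\ell M_s$ correspond to the tuples $(F_j)$ in
$\rmH^0(\ell\bH)^R$ that satisfy the equations
$F_j(u_ku)^\ell=F_k(u_ju)^\ell$ in $\rmH^0(3\ell\bH)$. We write these
equations in coordinates.

Choose $x_0,\dots,x_g$ in $\rmH^0(Y,H)$ that define a finite map to
$\P^g$, of degree $e$ say. Choose $x$ in $\rmH^0(Y,H)$ such that $x/x_0$
generates the extension of function fields. Consider the monomials of
degree $n$ in $x_0,\dots,x_g,x$ that have degree less than $e$ in~$x$.
They are linearly independent, and they span a subspace of codimension
$O(n^{g-1})$ in $\rmH^0(Y,nH)$. We look for $F_j$ that are combinations
of products of such monomials on the $m$ factors. There are at most
$C\prod(\ell d_i)^g$ unknowns. By Lemma~\ref{lem:volume}, the space of
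solutions has dimension at least $\frac c2\prod(\ell d_i)^g$ when $\ell$
is large.

A section $f$ of $nH$ is determined by the traces to $\P^g$ of
$f,xf,\dots,x^{e-1}f$. These traces are forms in $x_0,\dots,x_g$. Their
coefficients are bounded by their suprema on the unit polytorus, and so
by $c_v^n\sup\|f\|_v$. The same holds on $Y^m$, with traces in all
factors. By~\eqref{eq:u}, our equations become a linear system over $K$
whose coefficients are bounded by $c_v^{\ell d_1}$ at each place. The
number of unknowns is at most $C$ times the dimension of the space of
solutions. So Siegel's lemma \cite[\S2.9]{BG} gives a non-zero solution
of projective height at most~$C\ell d_1$, and the claim follows.
\end{proof}

\subsection{A minimal family of small height}\label{sec:family}

Suppose that Theorem~\ref{thm:height} is false. Put $h_k=\hh(a(y_k))$,
which tends to infinity. After passing to a subsequence, there is a
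$t'<t$ such that $h_N(y_k)\leq t'h_k$ for all~$k$. By the Mordell--Weil
theorem we may also assume that the unit vectors $a(y_k)/\sqrt{h_k}$
converge in $A(K)\otimes\R$. As $a^*\theta$ is big and the sequence is
generic, $h_H(y_k)=O(h_k)$.

By a \emph{small parameter} we mean a subsequence, together with points
$\sigma_k$ in some $\A^n(K)$, such that $h(\sigma_k)=o(h_k)$ and such that
$(\sigma_k,y_k)$ is generic in a closed subvariety $W_0$ of
$\A^n\times Y$. The last condition can always be achieved by passing to a
further subsequence, by noetherian induction. We allow $n=0$. Let $U_0$
be the closure of the image of $W_0$ in~$\A^n$.

We fix a small parameter for which $r=\dim W_0-\dim U_0$ is
\emph{minimal}. We have $r\geq1$. Indeed, $r=0$ would give
$h_H(y_k)=O(1+h(\sigma_k))=o(h_k)$, which is absurd.

Resolve the singularities of~$W_0$, take the Stein factorisation of the
map to~$U_0$, and shrink the base. We obtain:
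\begin{itemize}
\item a smooth affine variety~$U$, generically finite over~$U_0$, with
  an \'etale map $z$ to an affine space;
\item a smooth projective morphism $p\colon W\to U$ with geometrically
  connected fibres of dimension~$r$, where $W$ is birational to $W_0$
  and has a dominant morphism to~$Y$;
\item sections $x_0,\dots,x_r$ of~$H$ (general ones, chosen anew),
  without common zero on~$W$, that define on every fibre of $p$ a
  generically finite morphism to~$\P^r$, of constant degree~$\Delta$.
\end{itemize}
Put $\tau=(x_1/x_0,\dots,x_r/x_0)$. Let $W^\circ$ be a non-empty affine
open subset of $W$ on which $x_0\neq0$, the map $(z,\tau)$ is \'etale,
and the morphism to $Y$ is smooth. All but finitely many of the
$(\sigma_k,y_k)$ lift to points $w_k$ in $W^\circ(K)$. We fix affine
embeddings of $U$ and~$W^\circ$. Then
\begin{equation}\label{eq:heights}
h(p(w_k))=o(h_k),\qquad h(w_k)\leq Ch_k .
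\end{equation}

\subsection{Cauchy estimates}

For a point $P$ of an affine space, $|P|_v$ denotes the maximum of $1$
and the absolute values of its coordinates. The following is a form of
Eisenstein's theorem.

\begin{subLemma}\label{lem:disc}
Let $Z$ be a closed subvariety of an affine space, with an \'etale map
$\zeta\colon Z\to\A^n$. There are $C$ and $(c_v)$ with the following
property. For all $v$ and all $P$ in $Z(\C_v)$, the local inverse of
$\zeta$ at $P$ converges on the open polydisc of radius
$(c_v|P|_v^C)^{-1}$ around~$\zeta(P)$. On this polydisc, its coordinates
differ from those of $P$ by at most~$1$.
\end{subLemma}
\begin{proof}
Consider the jacobian matrix of $\zeta$ together with generators of the
ideal of~$Z$. As $\zeta$ is \'etale, it has a left inverse with entries
in~$\calO(Z)$. Write the formal inverse of $\zeta$ as
$\zeta(P)+w\mapsto P+\xi(w)$. Applying the left inverse to Taylor's
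formula gives an equation
\[
\xi=L(P)w+Q(P,\xi),
\]
where $L$ and $Q$ are fixed polynomials and $Q$ has order at least two
in~$\xi$. On a ball $|\xi|_v\leq(c_v|P|_v^C)^{-1}$, the right hand side
is a contraction in~$\xi$. It preserves that ball if $w$ satisfies a
bound of the same form. Iteration gives the result.
\end{proof}

Suppose that $Z$ maps to~$Y$, that some section $x$ of $H$ has no zero
on~$Z$, and that the quotients by $x$ of our basis of $\rmH^0(Y,H)$ are
among the coordinates. On the polydisc, the maximum of these quotients
grows by a factor at most~$2$, and not at all if $v$ is finite. Now take
such a chart on each of the $m$ factors, a point $P=(P_i)$, and a
section $f$ of~$\ell\bH$. Trivialise $\ell\bH$ with the sections~$x$, and
view the Taylor coefficient $f_\beta$ of multi-order
$\beta=(\beta_1,\dots,\beta_m)$ as an element of the fibre of $\ell\bH$
at~$P$. Cauchy's inequality gives
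\begin{equation}\label{eq:cauchy}
\|f_\beta\|_v\leq c_v^{\ell d_1}\prod_i\bigl(c_v|P_i|_v^C\bigr)^{|\beta_i|}
\cdot\sup\|f\|_v .
\end{equation}

We will use this on~$W^\circ$, and also on charts that cover all of~$W$.
Embed $W$ in a projective space over~$U$. As $p$ is smooth, $W$ is
covered by finitely many affine open subsets $\{\phi\neq0\}$, with $\phi$
forms of a common degree over $\calO(U)$, such that on each of them $z$
extends to a system of \'etale coordinates and some section of $H$ has
no zero. By the Nullstellensatz, a power of each homogeneous coordinate
lies in the ideal generated by the~$\phi$. Hence every $P$ in $W(\C_v)$
lies in one of these charts with
\begin{equation}\label{eq:chart}
|P|_v\leq c_v|p(P)|_v^C ,
\end{equation}
namely in the one for which $|\phi(P)|_v$ is largest.

\subsection{The leading coefficient along a fibre}

Choose indices $k_1<\dots<k_m$ and a large number~$D$. To lighten the
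notation we write $y_i$, $w_i$ and $h_i$ for the terms with index~$k_i$,
and we put $y=(y_i)$ and $w=(w_i)$. Let
$s_i=\lfloor\sqrt{D/h_i}\rfloor$. We let these choices run through a
sequence along which $k_1$, the ratios $h_{i+1}/h_i$, and $D/h_m$ all
tend to infinity. The symbol $o(\cdot)$ now refers to this sequence.

We have $d_ih_i=(1+o(1))D$ and $d_i/d_{i+1}\to\infty$. As the directions
of the $a(y_i)$ converge, $\hh(b_i^-(y))=o(D)$. So~\eqref{eq:M} gives
\begin{equation}\label{eq:upper}
h_{M_s}(y)\leq-m(t-t')D+o(D).
\end{equation}
By~\eqref{eq:heights} we also have
\[
E:=d_1+\sum_id_i\,h(p(w_i))=o(D).
\]

For each choice, take $\ell$ and $F$ as in Lemma~\ref{lem:siegel}, and
pull $F$ back to~$W^m$. It may vanish identically on the fibre
$\Phi=\prod_ip^{-1}(p(w_i))$. The functions $\zeta_i=z-z(p(w_i))$ on the
$m$ factors together form a regular sequence $\zeta$ that defines
$\Phi$ in a neighbourhood of~$\Phi$.

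A non-zero section of $nH$ on $Y$ has multiplicity at most $n(H^g)$ at
every point. As $W^\circ\to Y$ is smooth, the same bound holds for its
pullback at~$w_i$. So the Taylor expansion at $w_i$ up to order $n(H^g)$
is injective on $\rmH^0(Y,nH)$. A tensor product of injective maps is
injective. We apply this to an $F_j$ for which $u_j(y)\neq0$. It follows
that the expansion of $F$ at~$w$, in the coordinates $\zeta$ and
$\tau-\tau(w)$, contains a term whose exponent $\alpha$ in $\zeta$
satisfies
\[
|\alpha_i|\leq C\ell d_i\qquad\text{for all }i.
\]
Among these exponents we choose one that is minimal for the
coordinatewise order.

Let $I$ be the ideal generated by the $\zeta_\lambda^{\alpha_\lambda+1}$,
where $\lambda$ runs over the individual entries of~$\zeta$. Near $\Phi$,
the sheaf $\calO/(I,\zeta^\alpha)$ is a successive extension of copies of
$\calO_\Phi$, and $\Phi$ is integral. By minimality of~$\alpha$, the
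section $F$ is zero modulo $(I,\zeta^\alpha)$ at~$w$. So it is zero
modulo that ideal along all of~$\Phi$. Hence
\[
F\equiv\zeta^\alpha\Psi\pmod I
\]
for a non-zero section $\Psi$ of $\ell M_s$ on~$\Phi$. In any of our
charts, $\Psi_j=\Psi u_j^\ell$ is the coefficient of $\zeta^\alpha$ in the
expansion of~$F_j$. Now \eqref{eq:cauchy}, \eqref{eq:chart} and
Lemma~\ref{lem:siegel} give
\begin{equation}\label{eq:psi}
\sum_v\log\max_j\sup_{\Phi(\C_v)}\|\Psi_j\|_v\leq C\ell E .
\end{equation}

\subsection{End of the proof}

We use Faltings's product theorem \cite[\S3]{Fa1} in the following
form. It is a consequence of Evertse's explicit version
\cite[Corollary in \S1]{Eve}. That version produces a proper subvariety
of one factor, with bounds for its degree, its height and the degree of
its field of definition. The form $f$ below is obtained from its Chow
form, by taking a product of conjugates.

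\begin{subTheorem}\label{thm:product}
For every $\eta>0$ there is a constant $C_\eta$, depending only on
$\eta$, $m$ and~$r$, with the following property. Let $\mathcal G$ be a
non-zero multihomogeneous form on $(\P^r)^m$ over~$K$, of multidegree
$(\delta_i)$ with $\delta_i\geq C_\eta\delta_{i+1}$. Suppose that all its
partial derivatives of multi-order $\beta$ with
$\sum|\beta_i|/\delta_i\leq\eta$ vanish at a $K$-point~$(P_i)$. Then, for
some~$i$, the point $P_i$ is a zero of a non-zero form $f$ over $K$ with
\[
\deg f\leq C_\eta,\qquad\delta_i\,h(f)\leq C_\eta\bigl(\delta_1+h(\mathcal G)\bigr).
\]
\end{subTheorem}

\begin{subLemma}\label{lem:index}
Let $\eps>0$. For all but finitely many of our choices, the expansion of
$\Psi$ at $w$ in $\tau-\tau(w)$ has a non-zero term whose exponent $\beta$
satisfies $\sum_i|\beta_i|/(\ell d_i)\leq\eps$.
\end{subLemma}
\begin{proof}
Suppose that this fails for infinitely many choices. Take $j$ such that
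$\Psi_j\neq0$. Let $\mathcal G$ be the norm of $\Psi_j$ under the
generically finite morphism $\Phi\to(\P^r)^m$. It is a non-zero form of
multidegree $(\Delta^m\ell d_i)$. Its coefficients are bounded by its
supremum on the unit polytorus, so~\eqref{eq:psi} gives
$h(\mathcal G)\leq C\ell E$. The characteristic polynomial of $\Psi_j$
shows that the pullback of $\mathcal G$ is divisible by~$\Psi_j$. The
morphism is \'etale at~$w$. So Theorem~\ref{thm:product} applies, with
$\eta=\eps/\Delta^m$. For some~$i$, the point $\tau(w_i)$ is a zero of a
non-zero polynomial $f$ of bounded degree, with
\[
h(f)=O(E/d_i)=o(h_i).
\]

In this way we get an infinite subsequence of the $y_k$, with polynomials
$f_k$ of bounded degree and of height $o(h_k)$ such that
$f_k(\tau(w_k))=0$. We may assume that one fixed coefficient of $f_k$ is
equal to~$1$. Append the coefficients of $f_k$ to~$\sigma_k$, and pass to
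a subsequence to get a new small parameter, with varieties $W_1$
and~$U_1$. The projection $W_1\to W_0$ is dominant. The field $K(W_0)$ is
algebraic over $K(U_0)(\tau)$, and so $K(W_1)$ is algebraic over
$K(U_1)(\tau)$. But the $r$ entries of $\tau$ satisfy a non-zero
polynomial over~$K(U_1)$. Hence $\dim W_1-\dim U_1<r$, which contradicts
the choice made in Section~\ref{sec:family}.
\end{proof}

Take $\beta$ as in Lemma~\ref{lem:index}, minimal for the coordinatewise
order. The corresponding coefficient of $\Psi$ is then a well defined
non-zero element $\gamma$ of the fibre of $\ell M_s$ at~$y$, rational
over~$K$. The corresponding coefficient of $\Psi_j$ is
$\gamma\,u_j(y)^\ell$. At each place~$v$, choose $j$ for which
$\|u_j(y)\|_v$ is largest, and apply~\eqref{eq:cauchy} to~$\Psi_j$, on the
slice $\zeta=0$ of the polydisc in~$(W^\circ)^m$. By \eqref{eq:u},
\eqref{eq:psi} and~\eqref{eq:heights}, we get
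\[
-\ell\,h_{M_s}(y)=\sum_v\log\|\gamma\|_v
\leq C\ell E+C\sum_i|\beta_i|\,h_i\leq\ell\bigl(o(D)+C\eps D\bigr).
\]
Together with~\eqref{eq:upper}, this gives $m(t-t')\leq C\eps$. As $C$
does not depend on~$\eps$, that is false for small~$\eps$.
Theorem~\ref{thm:height} is proved.

\section{Two examples}\label{sec:examples}

\subsection{A surface of depth three without a hyperbolic curve below it}

Let $E$ be an elliptic curve and $A=E\times E$. Let $F_1$, $F_2$ and $F_3$
be the kernels of the maps $p_1,p_2,p_3\colon A\to E$ that send $(P,Q)$ to
$P$, $Q$ and $-P-Q$. Let $\ol X$ be the blow-up of $A$ at the origin, let
$D_i$ be the strict transform of~$F_i$, and let $X$ be the complement of
the~$D_i$. Its $S$-integral points away from the exceptional curve are
the pairs $(P,Q)$ such that $P$, $Q$ and $P+Q$ are non-zero and have the
same denominator outside~$S$.

The classes of the $D_i$ are independent. So $P_0=0$ and $G=A$, and
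$\alpha$ is birational. The class of $\sum n_iD_i$ comes from $A$ exactly
when $\sum n_i=0$. The classes in $V$ that vanish on $D_i$ are those in
$p_i^*\rmH^1(E)$. As $p_1+p_2+p_3=0$, we find
\[
\Xi=\Bigl\{\sum_ip_i^*\eta\otimes D_i\;:\;\eta\in\rmH^1(E)\Bigr\}.
\]
So $\gr_3(X)$ has dimension two, and the integral points of $X$ are not
dense.

This does not come from a curve. A dominant morphism from $X$ to a
hyperbolic curve would give two independent rational classes in
$\rmH^1(X)$ with cup product zero. Their exterior product would be a
non-zero rational element of $V_2$ with square zero. But $V_2$ consists
of the $\sum n_i[F_i]$ with $\sum n_i=0$, and the square of such an
element is $-\sum n_i^2$. Faltings's theorem on complements of ample
divisors does not apply directly either, because $\alpha(X)$ contains
the origin. For this surface, degeneracy also follows from~\cite{Blow}.

\subsection{Equality in the Betti number bound}\label{sec:sharp}

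Let $b_1\geq2q\geq0$. Take $E$ with $E(\C)=\C/\Z[i]$, and $A=E^q$, with
coordinates $z_j=x_j+iy_j$. For $j<k$, the form
\[
\de z_j\wedge\de\ol z_k-\de z_k\wedge\de\ol z_j
=2(\de x_j\wedge\de x_k+\de y_j\wedge\de y_k)
\]
is integral and of type $(1,1)$. So it is the class of a line bundle. Let
$T$ be the torus torsor given by these $\binom q2$ line bundles and by
$b_1-2q$ trivial ones. It has first Betti number~$b_1$ and
irregularity~$q$, and by Lemma~\ref{lem:dense} it has potentially dense
integral points.

Up to homotopy, $T$ is a principal torus bundle over a torus, so its
cohomology is that of the algebra $\calM$ in the proof of
Proposition~\ref{prop:gr3}. An element of type $(2,1)$ of the kernel of
$V\otimes V_2\to\ext^3V$ is a tensor $(c_{ljk})$ that is antisymmetric in
$(j,k)$ and symmetric in $(l,j)$. Such a tensor is zero. By conjugation
the whole kernel is zero, and so $b_2(T)=\binom{b_1}2-\binom q2$.

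\section{Some further remarks}\label{sec:remarks}

\subsection{The role of the rank conditions}

The methods in depth one and two map a curve to an abelian variety or to
a torus torsor. These targets acquire dense sets of integral points when
$K$ and $S$ grow, which is why both methods need a bound on a rank. One
might hope to continue the construction of~\cite{EL}, with a variety
above $T$ that has a nilpotent fundamental group of class three and
again a dense supply of integral points. Theorem~\ref{thm:main} shows
that no such variety exists.

\subsection{What is not proved}

The proof gives no bound for heights and no way to find the exceptional
closed subset. The reason is that Section~\ref{sec:heights} needs $m$
points of very large height to reach a contradiction, and (F) and (V)
are ineffective in the same way. The proof also concerns the integral
points themselves. It says nothing about the larger $p$-adic sets cut
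out by Kim's method.

In view of the results of~\cite{CDY} and Campana's conjectures,
Corollary~\ref{cor:solv} should hold without the solvability hypothesis.
By that corollary, the remaining task is to prove that a variety with
potentially dense integral points has no Zariski dense representation of
its fundamental group in a non-trivial connected semisimple group. Our
arguments do not reach that case.

\end{document}
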